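\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\D{\mathbf{D}}
\def\Si{\mathbf{S}}
\def\Nc{\mathcal{N}}
\def\Hc{\mathcal{H}}

\begin{document}

\title[Gauss maps and small functions]{On the defect relation with small functions for Gauss maps of complete minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53A10, 30D35; Secondary 30F45, 53C42}

\begin{abstract}
We prove that the non-integrated defects of the Gauss map of a nonflat complete minimal surface in $\R^3$ add up to at most four, even when the target values are replaced by small functions, such as arbitrary meromorphic functions of bounded type. For constant targets this lowers Fujimoto's bound six to the best possible one. As an application, we find the sharp upper bound for the measure of the set of directions omitted by the normals of a complete minimal surface in $\R^n$.
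\end{abstract}

\maketitle

\section*{Introduction}

Nevanlinna asked whether his defect relation for a meromorphic function on $\C$ remains true when the target values are replaced by functions of slower growth, called small functions. Osgood \cite{Og} and Steinmetz \cite{St} proved that it does. Yamanoi \cite{Ya} proved the stronger statement in which multiple points are counted only once.

The Gauss map $g$ of a nonflat complete minimal surface in $\R^3$ has a parallel theory. Xavier \cite{Xa} showed that $g$ omits at most $6$ values, and Fujimoto \cite{Fu88} obtained the sharp number $4$. Fujimoto \cite{Fu83} also introduced the non-integrated defect, or S-defect, which is defined by means of subharmonic functions, and he proved that these defects add up to at most $6$. He reached the bound $4$ in \cite{Fu89} for the smaller H-defect, where the subharmonic functions must be harmonic away from the preimage of the target. For recent work on the S-defect under the assumption of finite total curvature, see \cite{Ha, QC}.

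This leaves two problems. Is $4$ also the bound for the S-defect? Does the bound hold for small functions? To our knowledge both have been open, the second even for omitted functions. The theorems for $\C$ do not answer them. A function on the disk which omits three values has characteristic $O(\log\frac1{1-r})$, and this is the size of the error term in the second main theorem.

A third problem arises in higher codimension. Osserman \cite{Os64} proved that the normals of a nonflat complete minimal surface in $\R^n$ are dense in $\Si^{n-1}$. After the work of Chern and Osserman \cite{CO}, Fujimoto \cite{Fu90} and Ru \cite{Ru} showed that the generalized Gauss map omits at most $n(n+1)/2$ hyperplanes in general position. Hall \cite{Hl} studied the directions in general position omitted by the normals of a surface conformal to $\C$. For $n\ge4$, however, the set of all omitted directions can be infinite, and these theorems do not say how large its measure can be.

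In this paper we solve these three problems. Section 1 states the defect relation with small functions for complete metrics of the form $(1+|g|^2)^m|\omega|^2$, the class considered by Kawakami \cite{Ka}. The bound is $m+2$ (Theorem \ref{main}), and it is sharp. Section 2 contains the proof, which rests on a Schwarz lemma for a point moving among moving punctures and on a necessary condition for completeness. Section 3 gives applications. For minimal surfaces in $\R^3$ the bound is $4$ (Theorem \ref{R3}). In $\R^n$ the omitted normal directions lie on finitely many great $(n-3)$-spheres, and their measure is at most three times that of one such sphere (Theorem \ref{normals}). For $n\ge4$ equality can occur.

\section{Main results}

Let $\Sigma$ be a connected open Riemann surface. We identify its universal cover $D$ with $\C$ or with the unit disk $\D$, and we regard functions on $\Sigma$ as functions on $D$. The constant $\infty$ counts as a meromorphic function. Subharmonic functions may take the value $-\infty$, but not identically.

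For each meromorphic function $f$ on $D$ we fix a reduced representation $f=f_1/f_0$, where $f_0,f_1$ are holomorphic without common zeros. We write
$$
\|f\|=(|f_0|^2+|f_1|^2)^{1/2},\qquad [f,h]=f_0h_1-f_1h_0,\qquad |f,h|=\frac{|[f,h]|}{\|f\|\,\|h\|}.
$$
Thus $|f,h|\le1$ is the chordal distance, and $[f,h]$ vanishes exactly where $f=h$. The subharmonic function $\log\|f\|$ is determined by $f$ up to a harmonic function, so the following notions do not depend on the representations.

\begin{definition}\label{def}
Let $g$ and $a$ be meromorphic on $D$, with $g$ nonconstant.

(1) We call $a$ \emph{small} with respect to $g$ if for every $\eta>0$ there is a subharmonic function $u$ on $D$ with $\log\|a\|+u\le\eta\log\|g\|$.

(2) If $a$ is small and $a\not\equiv g$, its \emph{defect} is $\delta_g(a)=1-\inf\eta$. The infimum is over all $\eta>0$ for which there is a subharmonic function $u$ on $D$ such that $u\le\eta\log\|g\|$, and $u(z)-\log|z-\zeta|$ is bounded above near every zero $\zeta$ of $[g,a]$.
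\end{definition}

For constant $a$ this is the S-defect of \cite{Fu83, Fu89}, except that we work on the universal cover and ask no regularity of $u$. These changes can only increase the defect.

We say that $a$ is of \emph{bounded type} if it is a quotient of bounded holomorphic functions on $D$. On $\C$ this means constant, and on $\D$ it means of bounded Nevanlinna characteristic. If $a$ is of bounded type, then $\|a\|\,|h|\le1$ for some holomorphic $h\not\equiv0$. Taking $u=\log|h|+\eta\log|g_0|$, we see that $a$ is small with respect to every nonconstant $g$.

Our main theorem is the following.

\begin{theorem}\label{main}
Let $\Sigma$ be an open Riemann surface with a complete conformal metric
\begin{equation}\label{metric}
ds^2=(1+|g|^2)^m|\omega|^2,
\end{equation}
where $g$ is a nonconstant meromorphic function, $\omega$ is a holomorphic $1$-form and $m$ is a positive integer. If $a_1,\dots,a_q$ are distinct small functions with respect to $g$, all different from $g$, then
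$$
\sum_{j=1}^q\delta_g(a_j)\le m+2 .
$$
\end{theorem}

We say that $g$ \emph{omits} $a$ if $g(z)\ne a(z)$ for all $z\in D$.

\begin{corollary}\label{ramif}
In the situation of Theorem \ref{main}, suppose that every zero of $[g,a_j]$ has order at least $\nu_j$. We may put $\nu_j=\infty$ if some bounded holomorphic function $h\not\equiv0$ on $D$ vanishes at all these zeros. Then
$$
\sum_{j=1}^q\Bigl(1-\frac1{\nu_j}\Bigr)\le m+2 .
$$
In particular, $g$ omits at most $m+2$ small functions.
\end{corollary}

\begin{proof}
Let $\eta>0$. If $\nu_j$ is finite, choose a subharmonic $u$ with $\log\|a_j\|+u\le\eta\log\|g\|$. Then
$$
\nu_j^{-1}\bigl(\log|[g,a_j]|+u\bigr)\le\nu_j^{-1}(1+\eta)\log\|g\|,
$$
so $\delta_g(a_j)\ge1-1/\nu_j$. If $\nu_j=\infty$, take $|h|\le1$. The function $\log|h|+\eta\log|g_0|$ then shows that $\delta_g(a_j)=1$.
\end{proof}

\begin{remark}
The bound is attained. On $\C\setminus\{\alpha_1,\dots,\alpha_{m+1}\}$, the data $g=z$ and $\omega=dz/\prod_j(z-\alpha_j)$ give a complete metric, and $g$ omits $m+2$ constants \cite[Proposition 1.4]{Ka}. Smallness cannot be dropped, since this $g$ omits $g+c$ for every constant $c\neq0$.
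\end{remark}

\section{Proof of the main theorem}

Put $\lambda=2/(1-|z|^2)$, so that $\Delta\log\lambda=\lambda^2$ on $\D$. For a domain $Y\subset\D$ we write $\lambda_Y|dz|$ for its complete metric of curvature $-1$. For a function $f$ on $\D$ and $0<r<1$ we set
$$
M_r(f)=\frac1{2\pi}\int_0^{2\pi}f(re^{it})\,dt-f(0),\qquad \ell_r=M_r(\log\lambda)=\log\frac1{1-r^2}.
$$
For smooth $f$, Jensen's formula reads
\begin{equation}\label{jensen}
M_r(f)=\frac1{2\pi}\int_{|w|<r}\log\frac r{|w|}\,\Delta f(w)\,dA(w).
\end{equation}
We use Landau's theorem in the following form \cite{He}. There is an absolute constant $A$ such that every holomorphic $f\colon\D\to\C\setminus\{0,1\}$ satisfies
\begin{equation}\label{landau}
|f'/f|\le\lambda\bigl(\bigl|\log|f|\bigr|+A\bigr).
\end{equation}

\subsection{A Schwarz lemma for moving punctures}

We shall describe the position of $g$ among the $a_j$ by the points $1/(g-a_j)$, up to affine maps of $\C$. This is Kapranov's description \cite{Kp} of the moduli space of pointed spheres. We then compare moving targets with fixed ones by compactness. Comparisons of this kind underlie the work of Yamanoi \cite{Ya} and McQuillan (see \cite{Ga}).

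Fix $q\ge3$. A \emph{configuration} is a holomorphic map $x=(x_1,\dots,x_q)\colon\D\to\C^q$ such that each difference $x_i-x_j$ is zero-free or identically zero, and not all differences are identically zero. Put
$$
\rho_x=\Bigl(\sum_{i<j}|x_i-x_j|^2\Bigr)^{1/2},\qquad\psi_x=\log\rho_x .
$$
The \emph{cross ratios} of $x$ are the functions
$$
\chi_{ijkl}=\frac{(x_i-x_j)(x_k-x_l)}{(x_i-x_l)(x_k-x_j)}
$$
formed from four different functions $x_i,x_j,x_k,x_l$. We call $x$ \emph{simple} if all $q$ functions are different. In that case we put
$$
\theta_x=\tfrac12\sum\log(1+|\chi_{ijkl}|^2),
$$
summed over all ordered quadruples of distinct indices. For $q=3$ the sum is empty. The functions $\psi_x$ and $\theta_x$ are smooth and subharmonic.

The first lemma treats fixed targets. Its constant does not depend on their position. The small exponent $\eta$ plays the same role as in \cite{Fu88}.

\begin{lemma}\label{fixed}
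For $0<\eta<1/3$ there is a constant $C=C(q,\eta)$ such that every configuration $x$ with constant cross ratios satisfies
$$
(1-3\eta)M_r(\psi_x)\le\ell_r+C\qquad(0<r<1).
$$
\end{lemma}

\begin{proof}
We drop the subscript $x$. If there are only two different functions among the $x_i$, then $\psi$ is harmonic and there is nothing to prove. So assume that there are at least three. The expressions
\begin{align*}
V_{ijk}&=(x_j-x_i)(x_k-x_i)(x_k-x_j),\\
W_{ijk}&=(x_j-x_i)(x_k-x_i)'-(x_k-x_i)(x_j-x_i)'
\end{align*}
are alternating in $i,j,k$. For three different functions, the quotient $\alpha_{ijk}=W_{ijk}/V_{ijk}$ is therefore holomorphic and symmetric, and
\begin{equation}\label{ratio}
\Bigl(\log\frac{x_k-x_i}{x_j-x_i}\Bigr)'=\alpha_{ijk}\,(x_k-x_j).
\end{equation}
Subtracting the same identity with $l$ in place of $i$, we see that $(\alpha_{ijk}-\alpha_{ljk})(x_k-x_j)$ is the logarithmic derivative of a cross ratio. Hence all $\alpha_{ijk}$ equal one function $\alpha$, and $W_{ijk}=\alpha V_{ijk}$ for all indices. Put
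$$
V=\Bigl(\sum_{i<j<k}|V_{ijk}|^2\Bigr)^{1/2},\qquad t=\frac V{\rho^3}\in(0,1],\qquad \mu=|\alpha|\,\rho\,t^\eta=|\alpha|\,V^\eta\rho^{1-3\eta}.
$$

We have $\Delta\psi=2\rho^{-4}\sum|fh'-hf'|^2$, summed over unordered pairs $\{f,h\}$ of the differences $x_i-x_j$ with $i<j$. Each of these Wronskians is a sum of at most four terms $\pm W_{1jk}$. Thus, with $C_1=C_1(q)$,
\begin{equation}\label{lap}
\Delta\psi\le C_1(|\alpha|\rho t)^2\le C_1\mu^2 .
\end{equation}
If $\alpha\equiv0$, then $\psi$ is harmonic. So assume $\alpha\not\equiv0$. Then $\log\mu-(1-3\eta)\psi=\log|\alpha|+\eta\log V$ is subharmonic.

Next we show that
\begin{equation}\label{mubound}
\mu\le C_2\lambda,\qquad C_2=C_2(q,\eta).
\end{equation}
At a given point choose $i,k$ so that $d=|x_k-x_i|$ is maximal. Then $d\le\rho\le qd$. Choose $j$ so that $s=\min(|x_j-x_i|,|x_j-x_k|)$ is maximal. Then $0<s\le d$. We may assume $s=|x_j-x_i|$, so that $|x_k-x_j|\ge d/2$. By \eqref{ratio} and by \eqref{landau} for $(x_j-x_i)/(x_k-x_i)$,
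$$
|\alpha|\,d\le2\lambda\bigl(\log(d/s)+A\bigr).
$$
Every coordinate lies within $s$ of $x_i$ or of $x_k$. Hence among any three coordinates two are within $2s$ of each other, and $t\le C(q)\,s/d$. Since $y^\eta(\log(1/y)+A)$ is bounded for $0<y\le1$, we obtain \eqref{mubound}.

Now put $c=1/(2\sqrt{C_1})$ and $w=\max\{\log\mu,\log(c\lambda)\}$. On the open set $\{\mu<2c\lambda\}$ the function $\log(c\lambda)-(1-3\eta)\psi$ is subharmonic, by \eqref{lap}. On the open set $\{\mu>c\lambda\}$ we have $w=\log\mu$. Thus $w-(1-3\eta)\psi$ is subharmonic on both sets, and hence on $\D$. By \eqref{mubound}, $|w-\log\lambda|$ is bounded in terms of $q$ and $\eta$. Therefore $(1-3\eta)M_r(\psi)\le M_r(w)\le\ell_r+C$.
\end{proof}

\begin{lemma}\label{moving}
\textup{(1)} There is a constant $C=C(q)$ such that $\Delta\psi_x\le C\lambda^2$ and $\Delta\theta_x\le C\lambda^2$ for every simple configuration $x$.

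\textup{(2)} For every $\varepsilon>0$ there are $r\in(0,1)$ and $C_0>0$, depending only on $q$ and $\varepsilon$, such that every simple configuration satisfies
$$
M_r(\psi_x)\le(1+\varepsilon)\ell_r+C_0M_r(\theta_x).
$$
\end{lemma}

\begin{proof}
Renumber so that $|x_2-x_1|$ is the largest difference at $z=0$, and replace each $x_j$ by $(x_j-x_1)/(x_2-x_1)$. This preserves $\theta_x$ and changes $\psi_x$ by a harmonic function. Now $x_1=0$ and $x_2=1$. For $j\ge3$ the function $x_j$ omits $0$ and $1$, and $|x_j(0)|\le1$. By Schottky's theorem, the configurations normalized in this way are locally uniformly bounded. They also satisfy $\rho_x\ge1$.

It follows that $\Delta\psi_x(0)\le C$. Each cross ratio omits $0,1,\infty$, so its spherical derivative at $0$ is bounded by an absolute constant, by the theorems of Montel and Marty. Hence $\Delta\theta_x(0)\le C$. Composing $x$ with automorphisms of $\D$ gives (1).

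For (2), choose $\eta$ with $(1-3\eta)^{-1}<1+\varepsilon$. Then choose $r$ so close to $1$ that
\begin{equation}\label{choice}
\frac{\ell_r+C(q,\eta)}{1-3\eta}<(1+\varepsilon)\ell_r,
\end{equation}
with the constant of Lemma \ref{fixed}. Suppose that no $C_0$ works for this $r$. Then there are normalized simple configurations $x^{(n)}$ with
$$
M_r(\psi_{x^{(n)}})>(1+\varepsilon)\ell_r+nM_r(\theta_{x^{(n)}}).
$$
The left side is bounded by (1), so $M_r(\theta_{x^{(n)}})\to0$. A subsequence converges locally uniformly to a map $y$. By Hurwitz's theorem $y$ is a configuration, and $M_r(\psi_y)\ge(1+\varepsilon)\ell_r$.

Each cross ratio $\chi$ of $y$ is the locally uniform limit of the corresponding cross ratios of $x^{(n)}$. Hence $M_r(\log(1+|\chi|^2))=0$, and $\chi$ is constant by \eqref{jensen}. Lemma \ref{fixed} now applies to $y$ and contradicts \eqref{choice}.
\end{proof}

Next we turn this inequality between means into a pointwise one. The device of averaging a weight at the cost of a bounded function is familiar from sampling theory \cite{BO}. We define $\psi_x$ and $\theta_x$ on a domain $Y$ by the same formulas as on $\D$.

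\begin{proposition}\label{schwarz}
Let $Y\subset\D$ be a domain, and let $x\colon Y\to\C^q$ be holomorphic with pairwise distinct coordinates at every point. Let $\varepsilon>0$, and let $C_0$ be as in Lemma \ref{moving}. Then there is a bounded smooth function $b$ on $Y$ such that
$$
(1+\varepsilon)\log\lambda_Y+C_0\theta_x-\psi_x+b
$$
is subharmonic on $Y$.
\end{proposition}

\begin{proof}
Let $\pi\colon\D\to Y$ be a universal covering and put
$$
f=(1+\varepsilon)\log\lambda+C_0\theta_{x\circ\pi}-\psi_{x\circ\pi}.
$$
This differs from the pull-back of $(1+\varepsilon)\log\lambda_Y+C_0\theta_x-\psi_x$ by the harmonic function $(1+\varepsilon)\log|\pi'|$. Let $\widetilde\Delta=\lambda^{-2}\Delta$ be the hyperbolic Laplacian. Then $\widetilde\Delta f$ is invariant under the deck group, and it is bounded by Lemma \ref{moving}(1).

Take $r$ from Lemma \ref{moving}(2). By \eqref{jensen} for $\log\lambda$,
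$$
d\nu(w)=\frac1{2\pi\ell_r}\log^+\frac r{|w|}\;\lambda(w)^2\,dA(w)
$$
is a probability measure. It is invariant under rotations and supported in $\{|w|\le r\}$. For a smooth function $h$ on $\D$ put
$$
Ph(z)=\int h(\tau_z(w))\,d\nu(w),\qquad\tau_z(w)=\frac{w+z}{1+\bar zw}.
$$
The operator $P$ is an average of means over hyperbolic circles, so it commutes with $\widetilde\Delta$ \cite[Chapter II, \S4]{Hg}. By \eqref{jensen},
$$
\widetilde\Delta(Pf)(z)=P(\widetilde\Delta f)(z)=\ell_r^{-1}M_r(f\circ\tau_z).
$$
Since $\log\lambda\circ\tau_z-\log\lambda$ is harmonic, Lemma \ref{moving}(2) applied to $x\circ\pi\circ\tau_z$ shows that the right side is nonnegative. Thus $Pf$ is subharmonic. Finally, put
$$
b(z)=Pf(z)-f(z)=\int M_{|w|}(f\circ\tau_z)\,d\nu(w).
$$
By \eqref{jensen}, $|b|\le\ell_r\sup|\widetilde\Delta f|$, and $b$ is obtained from $\widetilde\Delta f$ by an operation that commutes with the automorphisms of $\D$. Hence $b$ descends to $Y$, and it has the required properties.
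\end{proof}

\subsection{Large defects restrict the growth}

The next statement does not involve the metric.

\begin{proposition}\label{growth}
Let $g$ be a nonconstant meromorphic function on $\D$. Let $a_1,\dots,a_q$ be distinct small functions with respect to $g$, all different from $g$. If
$$
0<\gamma<\sum_{j=1}^q\delta_g(a_j)-2,
$$
then there is a subharmonic function $v$ on $\D$ with $\gamma\log\|g\|+v\le\log\lambda$.
\end{proposition}

\begin{proof}
Since defects are at most $1$, we have $q\ge3$. Choose numbers $\eta_j$ and functions $u_j$ for $a_j$ as in Definition \ref{def}(2), and choose $\varepsilon>0$, so that
\begin{equation}\label{etas}
\frac{q-2}{1+2\varepsilon}-\sum_j\eta_j>\gamma .
\end{equation}
Put $G_j=[g,a_j]$ and $A_{ij}=[a_i,a_j]$. Let $S$ be the discrete set of zeros of the $G_j$ and of the $A_{ij}$ with $i\ne j$, and let $Y=\D\setminus S$. We write
$$
L=\log\|g\|,\qquad L_a=\sum_j\log\|a_j\|,
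$$
and $f\sim h$ means that $f-h$ is harmonic on $Y$.

\emph{Step 1. The configuration.}
Put $x_j=A_{j1}/(G_jG_1)$. The identity $A_{ij}G_k+A_{jk}G_i+A_{ki}G_j=0$ gives
$$
x_i-x_j=\frac{A_{ij}}{G_iG_j},\qquad\chi_{ijkl}=\frac{A_{ij}A_{kl}}{A_{il}A_{kj}} .
$$
In particular the $x_j$ are holomorphic and pairwise distinct at every point of $Y$. We have
$$
\psi_x\sim(q-2)L+L_a+\log Z,\qquad Z^2=\sum_{i<j}|a_i,a_j|^2\prod_{k\ne i,j}|g,a_k|^2 .
$$
Put $p=\prod_{i<j}|a_i,a_j|$, so that $\log p\sim-(q-1)L_a$. At a given point let $a_i$ be the target closest to $g$. Then $|g,a_k|\ge\frac12|a_i,a_k|$ for all $k\ne i$, and so $Z\ge2^{2-q}p$. Thus in the relation
$$
-\psi_x\sim-(q-2)L+(q-2)L_a-\log(Z/p)
$$
the last term is bounded above. Similarly,
\begin{multline*}
\tfrac12\log(1+|\chi_{ijkl}|^2)\sim\log\bigl(\|a_i\|\|a_j\|\|a_k\|\|a_l\|\bigr)\\
+\tfrac12\log\bigl(|a_i,a_j|^2|a_k,a_l|^2+|a_i,a_l|^2|a_k,a_j|^2\bigr),
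\end{multline*}
and the last term is bounded above. Summing, we find that $\theta_x$ is equivalent to a nonnegative multiple of $L_a$ plus a function bounded above.

By Proposition \ref{schwarz}, there are therefore a constant $C_3=C_3(q,\varepsilon)>0$ and a smooth function $U\le0$ on $Y$ such that
$$
H=(1+\varepsilon)\log\lambda_Y-(q-2)L+C_3L_a+U
$$
is subharmonic on $Y$.

\emph{Step 2. A pseudometric on the disk.}
By \eqref{etas} we can choose $\eta>0$ so small that, with $\beta=\sum_j\eta_j+(q-1)\eta$,
$$
\gamma':=\frac{q-2-C_3\eta}{1+2\varepsilon}-\beta>\gamma .
$$
Since the $a_j$ are small, there is a subharmonic $u_0$ on $\D$ with $L_a+u_0\le\eta L$. The subharmonic function
$$
u=\sum_{j=1}^qu_j+\sum_{i<j}\log|A_{ij}|+(q-1)u_0
$$
satisfies $u\le\beta L$, because $\sum_{i<j}\log|A_{ij}|\le(q-1)L_a$. Moreover $u(z)-\log|z-\zeta|$ is bounded above near each $\zeta\in S$. Define $\Lambda\ge0$ on $Y$ by
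$$
\log\Lambda=\log\lambda_Y+(u-\beta L)+\frac{U+C_3(L_a+u_0-\eta L)}{1+2\varepsilon}.
$$
Then
\begin{equation}\label{Lam1}
\Lambda\le\lambda_Y\,e^{u-\beta L}\le\lambda_Y .
\end{equation}
With $c=\varepsilon/(1+2\varepsilon)$, the definition of $H$ gives
\begin{equation}\label{Lam2}
\log\Lambda=c\log\lambda_Y+\gamma'L+u+\frac{H+C_3u_0}{1+2\varepsilon}.
\end{equation}
Every term on the right of \eqref{Lam2} is subharmonic on $Y$. Near $\zeta\in S$, comparison with a punctured disk gives $|z-\zeta|\lambda_Y(z)\to0$. Hence $\Lambda(z)\to0$ as $z\to\zeta$, by \eqref{Lam1}. Put $\Lambda=0$ on $S$. Then $\log\Lambda-\gamma L$ is subharmonic on all of $\D$.

\emph{Step 3. Ahlfors' argument \cite{Ah}.}
For $0<s<1$ let $\lambda_s=2s/(s^2-|z|^2)$. The function $w=\log(\sqrt c\,\Lambda/\lambda_s)$ is upper semicontinuous on $\{|z|<s\}$ and tends to $-\infty$ at the boundary. Suppose that its maximum is positive and is attained at $z_0$. Then $z_0\in Y$, and $c\lambda_Y^2>\lambda_s^2$ at $z_0$ by \eqref{Lam1}. So $c\log\lambda_Y-\log\lambda_s$ has positive Laplacian near $z_0$. By \eqref{Lam2}, $w$ is this function plus a subharmonic one, and it cannot have a maximum at $z_0$.

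Thus $w\le0$. Letting $s\to1$, we get $\sqrt c\,\Lambda\le\lambda$. The function $v=\log(\sqrt c\,\Lambda)-\gamma L$ is as required.
\end{proof}

\subsection{Completeness forces growth}

We use the method of Fujimoto \cite{Fu88} (see also \cite[Section 2]{Ka}), in which one applies the Schwarz lemma on a maximal disk of an auxiliary flat metric. That method needs a harmonic weight. To admit a subharmonic one, we first replace it by a holomorphic function. For this we use the following consequence of H\"ormander's estimates \cite[Theorems 4.4.4 and 4.4.5]{Ho}: for every subharmonic $w$ on $\D$ there is a holomorphic $F\not\equiv0$ with $\int_{\D}|F|^2e^{-w}\,dA<\infty$.

\begin{proposition}\label{complete}
Let $\varphi$ be a smooth subharmonic function on $\D$. Suppose that
$$
\kappa\varphi+v\le\log\lambda
$$
for some $\kappa>1$ and some subharmonic function $v$. Then the metric $e^\varphi|dz|$ is not complete.
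\end{proposition}

\begin{proof}
Choose an integer $N$ with $N/\kappa+1\le N-1$. Choose a holomorphic $F\not\equiv0$ such that $|F|^2e^{-2Nv/\kappa}$ is integrable. By the hypothesis, $|F|^2e^{2N\varphi}\lambda^{-2N/\kappa}$ is integrable too. The function $|F|^2e^{2N\varphi}$ is subharmonic. Its mean value inequality on the disk of center $z$ and radius $(1-|z|)/2$ gives
\begin{equation}\label{Fbound}
|F|\,e^{N\varphi}\le C\lambda^{N/\kappa+1}\le C\lambda^{N-1}.
\end{equation}

Our flat metric is $|dz/F|$. Take $z_0$ with $F(z_0)\ne0$, and solve
$$
\Phi'(w)=F(\Phi(w)),\qquad\Phi(0)=z_0 .
$$
Let $R$ be the largest radius for which $\Phi$ exists as a holomorphic map $\{|w|<R\}\to\D$. Since $\Phi$ is nonconstant, $R<\infty$ by Liouville's theorem. By \eqref{Fbound} and the Schwarz--Pick lemma,
$$
\bigl(e^{\varphi\circ\Phi}|\Phi'|\bigr)^N\le C\bigl((\lambda\circ\Phi)\,|\Phi'|\bigr)^{N-1}\le C\Bigl(\frac{2R}{R^2-|w|^2}\Bigr)^{N-1}.
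$$
As $(N-1)/N<1$, the images of all radii have uniformly bounded length in the metric $e^\varphi|dz|$.

If this metric were complete, $\Phi$ would take its values in a compact set $K\subset\D$. There is $\varepsilon_0>0$ such that every solution of the differential equation with initial value in $K$ exists on a disk of radius $\varepsilon_0$. By uniqueness, these local solutions extend $\Phi$ to $\{|w|<R+\varepsilon_0\}$. This contradicts the choice of $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $D=\C$. We average the inequalities of Definition \ref{def} over circles and use Jensen's formula. In the usual notation this gives $T(r,a_j)=o(T(r,g))$ and
$$
\overline N(r,a_j,g)\le\bigl(1-\delta_g(a_j)+o(1)\bigr)T(r,g).
$$
Yamanoi's theorem \cite[Corollary 1]{Ya} states that, for such functions and every $\varepsilon>0$,
$$
(q-2-\varepsilon)T(r,g)\le\sum_j\overline N(r,a_j,g)
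$$
outside an exceptional set of $r$, and in particular for arbitrarily large $r$. Hence $\sum_j\delta_g(a_j)\le2$.

Now let $D=\D$. Since \eqref{metric} is a Riemannian metric, $\omega=g_0^mh\,dz$ with $h$ holomorphic and zero-free. The lifted metric is complete and equals $e^\varphi|dz|$, where $\varphi=m\log\|g\|+\log|h|$. If $\sum_j\delta_g(a_j)>m+2$, Proposition \ref{growth} gives $\gamma>m$ and a subharmonic $v$ with $\gamma\log\|g\|+v\le\log\lambda$. With $\kappa=\gamma/m>1$ this reads
$$
\kappa\varphi+(v-\kappa\log|h|)\le\log\lambda,
$$
which contradicts Proposition \ref{complete}.
\end{proof}

\section{Applications}

\subsection{Gauss map of minimal surfaces in $\R^3$}

An oriented minimal surface in $\R^3$ has Weierstrass data $(g,\omega)$, in which $g$ is the Gauss map followed by stereographic projection. Its induced metric is a constant multiple of $(1+|g|^2)^2|\omega|^2$, and $g$ is constant only for a plane \cite{Os86}. The case $m=2$ of Theorem \ref{main} therefore solves the first two problems of the Introduction.

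\begin{theorem}\label{R3}
Let $g$ be the Gauss map of a nonflat complete minimal surface in $\R^3$. If $a_1,\dots,a_q$ are distinct small functions with respect to $g$, all different from $g$, then
$$
\sum_{j=1}^q\delta_g(a_j)\le4 .
$$
In particular, the S-defects of $g$ add up to at most $4$, and $g$ omits at most $4$ functions of bounded type.
\end{theorem}

Scherk's doubly periodic surface shows that $4$ is best possible. As a concrete instance, let the surface be conformally parametrized by $\D$. By Corollary \ref{ramif}, the equation $g(z)=R(z)$ has infinitely many solutions in $\D$ for all rational functions $R$, with at most four exceptions.

\subsection{Normals of minimal surfaces in $\R^n$}

Let $X\colon\Sigma\to\R^n$ be a connected complete minimal surface which is not a plane. Let $E\subset\Si^{n-1}$ be the set of unit vectors that are normal to $X$ at no point. Let $k\ge3$ be the dimension of the smallest affine subspace containing $X(\Sigma)$. We write $\Hc^{n-3}$ for Hausdorff measure, and we put
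$$
c_3=2,\qquad c_4=3,\qquad c_k=1\quad(k\ge5).
$$

\begin{theorem}\label{normals}
The set $E$ is contained in finitely many great $(n-3)$-spheres. At most $c_k$ great $(n-3)$-spheres meet $E$ in a set of positive $\Hc^{n-3}$-measure. Consequently
\begin{equation}\label{measure}
\Hc^{n-3}(E)\le c_k\,\Hc^{n-3}(\Si^{n-3}).
\end{equation}
\end{theorem}

We pass to the universal cover $D$ and put $\phi=\partial X/\partial z$. This is a holomorphic map into $\C^n\setminus\{0\}$ with $\langle\phi,\phi\rangle=0$, where $\langle\,,\rangle$ is the complex bilinear product. The metric $|\phi||dz|$ is complete, and the point $[\phi]$ of projective space is not constant.

For $v\in\R^n$ put $\phi_v=\langle\phi,v\rangle$. Then $v$ is normal exactly at the zeros of $\phi_v$. So the cone over $E$ is the Borel set
$$
\widehat E=\{v\in\R^n\;;\;\phi_v\text{ has no zeros}\}.
$$
For a real subspace $H$, let $\phi_H$ be the component of $\phi$ in $H\otimes\C$. If $H=e^\perp$ with $|e|=1$, then $\phi_e^2=-\langle\phi_H,\phi_H\rangle$. Hence, whenever $H$ has codimension at most one,
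\begin{equation}\label{hyper}
|\phi|^2\le2|\phi_H|^2,\qquad\text{and $[\phi_H]$ is not constant.}
\end{equation}

\begin{lemma}\label{finite}
The set $\widehat E$ is contained in finitely many subspaces of codimension two.
\end{lemma}

\begin{proof}
Let $H$ have codimension at most one, and put $d=\dim H$. By \eqref{hyper}, the map
$$
\operatorname{Re}\int(\phi_H,\sqrt{-1}\,\phi_H)\,dz
$$
is a nonflat complete minimal surface in $\R^{2d}$. By the theorem of Fujimoto and Ru \cite{Fu90, Ru}, its generalized Gauss map omits at most $d(2d+1)$ hyperplanes in general position.

Let $v_1,\dots,v_q\in\widehat E\cap H$ be in general position in $H$, that is, any $d$ or fewer of them are linearly independent. Suppose $q\ge2d$. For generic $w_j\in H\otimes\C$, any $2d$ of the vectors $(v_j,w_j)$ are linearly independent. Indeed, each of the determinants concerned is a nonzero polynomial in the $w_j$. The same then holds for the vectors $(v_j-\sqrt{-1}\,w_j,w_j)$. Their products with $(\phi_H,\sqrt{-1}\,\phi_H)$ are the zero-free functions $\phi_{v_j}$. Hence $q\le d(2d+1)$.

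So $\widehat E\cap H$ has a finite maximal subset in general position. Every vector of $\widehat E\cap H$ lies in the span of at most $d-1$ members of this subset. Thus $\widehat E\cap H$ lies in finitely many hyperplanes of $H$. Apply this first to $H=\R^n$, and then to each of the resulting hyperplanes.
\end{proof}

Let $\Nc$ be the field of finite meromorphic functions of bounded type on $D$. We call a subspace $W\subset\R^n$ of codimension two \emph{thick} if $\widehat E\cap W$ has positive Lebesgue measure in $W$.

\begin{lemma}\label{thick}
If $W$ is thick, there is $v\in\widehat E\cap W$ such that $\phi_w/\phi_v\in\Nc$ for all $w\in W$.
\end{lemma}

\begin{proof}
Fix a basis $w_1,\dots,w_{n-2}$ of $W$. By Fubini's theorem, almost every $v\in\widehat E\cap W$ has the property that each of the sets $\{t\in\R\,;\,v+tw_i\in\widehat E\}$ has positive length. For $t\ne0$ in the $i$th set, $\phi_{w_i}/\phi_v$ omits the value $-1/t$. So this function omits a set of positive length, and hence of positive logarithmic capacity. If $D=\D$, it is of bounded type by the theorem of Nevanlinna and Frostman \cite{Ne}. If $D=\C$, it is constant. The lemma follows by linearity.
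\end{proof}

\begin{proof}[Proof of Theorem \ref{normals}]
By Lemma \ref{finite}, it remains to show that there are at most $c_k$ thick subspaces. The subspace $K=\{w\,;\,\phi_w\equiv0\}$ has dimension $n-k$.

If $k=3$, the surface lies in a translate of $K^\perp\cong\R^3$. Its Gauss map omits at most two antipodal pairs, by \cite{Fu88} or Theorem \ref{R3}. Hence $\widehat E$ lies in at most two subspaces of the form $\R v\oplus K$, and we are done.

Let $k\ge4$. Suppose that $W_1\ne W_2$ are thick, and take $v_1,v_2$ as in Lemma \ref{thick}. Put $g=\phi_{v_1}/\phi_{v_2}$, with the reduced representation $(g_0,g_1)=(\phi_{v_2},\phi_{v_1})$. The space $H=W_1+W_2$ has codimension at most one. For each $w\in H$ we have
\begin{equation}\label{combo}
\phi_w=\alpha\,\phi_{v_1}+\beta\,\phi_{v_2}\quad\text{with holomorphic }\alpha,\beta\in\Nc .
\end{equation}
Apply this to a basis of $H$, clear denominators and use \eqref{hyper}. We obtain a holomorphic $B\not\equiv0$ with $|B|\,|\phi|\le\|g\|$. If $D=\D$, Proposition \ref{complete} with $\varphi=\log|\phi|$ now shows that
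\begin{equation}\label{nogrowth}
\gamma\log\|g\|+v\le\log\lambda\quad\text{is impossible for $\gamma>1$ and subharmonic $v$.}
\end{equation}

We claim that $g\notin\Nc$. If $D=\D$ and $g\in\Nc$, then $\|g\|\,|h|\le1$ for some holomorphic $h\not\equiv0$. This violates \eqref{nogrowth} with $\gamma=2$ and $v=2\log|h|$. If $D=\C$ and $g\in\Nc$, then $[\phi_H]$ is constant by \eqref{combo}, contrary to \eqref{hyper}. This proves the claim.

If some $w\in W_1\cap W_2$ had $\phi_w\not\equiv0$, then
$$
g=\frac{\phi_w/\phi_{v_2}}{\phi_w/\phi_{v_1}}
$$
would belong to $\Nc$. Hence $W_1\cap W_2\subset K$. Since $\dim(W_1\cap W_2)\ge n-4$, we get $k=4$ and $H=\R^n$. In particular, for $k\ge5$ there is at most one thick subspace.

Finally, let $k=4$ and suppose that $W_1,\dots,W_4$ are distinct thick subspaces, with vectors $v_1,\dots,v_4$ as in Lemma \ref{thick}. By \eqref{combo},
$$
\phi_{v_j}=\alpha_j\phi_{v_1}+\beta_j\phi_{v_2},
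$$
and $\alpha_j,\beta_j$ have no common zero because $\phi_{v_j}$ has no zero. The function $a_j=-\beta_j/\alpha_j$, with reduced representation $(-\alpha_j,\beta_j)$, is of bounded type. It satisfies $[g,a_j]=\phi_{v_j}$, so $g$ omits it. The four functions $a_j$ are distinct. Indeed, $a_i\equiv a_j$ would give $\phi_{v_i}/\phi_{v_j}\in\Nc$, against the claim applied to $W_i$ and $W_j$.

If $D=\C$, this contradicts Picard's theorem. If $D=\D$, then $\sum_j\delta_g(a_j)=4$, and Proposition \ref{growth} with $\gamma=3/2$ contradicts \eqref{nogrowth}.
\end{proof}

\begin{proposition}\label{sharp}
For all $3\le k\le n$, the constant $c_k$ in \eqref{measure} is best possible. For $k=3$ and $k=4$ equality occurs.
\end{proposition}

\begin{proof}
If a surface in $\R^k$ is regarded as lying in $\R^n$, then $\widehat E$ is replaced by $\widehat E\times\R^{n-k}$. The ratio of the two sides of \eqref{measure} does not change, so we may assume $k=n$.

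For $n=3$, Scherk's doubly periodic surface omits two antipodal pairs of normals.

For $n=4$, take the closed complex curve $e^{w_1}-e^{w_2}=1$ in $\C^2$. In the local coordinate $z=e^{w_1}$, the differentials of $w_1$, $w_2$ and $w_2-w_1$ are
$$
\frac{dz}z,\qquad\frac{dz}{z-1},\qquad\frac{dz}{z(z-1)},
$$
and they have no zeros. So the real parts of the nonzero complex multiples of these three linear forms have no critical points on the curve. Hence $E$ contains three great circles.

Let $n\ge5$. Jorge and Xavier \cite{JX} constructed a zero-free holomorphic function $f$ on $\D$ such that $(|f|+|f|^{-1})|dz|$ is complete. For small $\varepsilon>0$ put
$$
h=(1,\varepsilon z,\dots,\varepsilon z^{n-3}),\qquad Q=\langle h,h\rangle,
$$
so that $1/2\le|Q|\le3/2$ on $\D$, and put
$$
\phi=\Bigl(h,\ \frac12\Bigl(f-\frac Qf\Bigr),\ \frac1{2\sqrt{-1}}\Bigl(f+\frac Qf\Bigr)\Bigr).
$$
Then $\langle\phi,\phi\rangle=0$ and $2|\phi|^2\ge|f|^2+|Q/f|^2$. Thus $X=2\operatorname{Re}\int\phi\,dz$ is a complete minimal surface in $\R^n$.

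Suppose that $\phi_v\equiv0$. If one of the last two entries of $v$ were nonzero, then $|f|-|Q/f|$ would be bounded. Then $f$ and $1/f$ would be bounded, contrary to the choice of $f$. So both entries vanish, and then $v=0$. Hence $k=n$.

The set $E$ contains every unit vector $v\in\R^{n-2}\times\{0\}$ whose first entry has absolute value greater than $\varepsilon\sqrt n$. The measure of the set of these vectors tends to $\Hc^{n-3}(\Si^{n-3})$ as $\varepsilon\to0$.
\end{proof}

\subsection{Other classes of surfaces}

Several other Gauss maps come with a complete metric of the form \eqref{metric}. We refer to \cite[Section 3]{Ka} for the definitions and for the following facts. The Lorentzian Gauss map of a weakly complete maxface has $m=2$. The Lagrangian Gauss map of a weakly complete improper affine front has $m=1$, and so does the ratio of canonical forms of a weakly complete flat front in hyperbolic $3$-space. In addition, the hyperbolic Gauss map of a complete surface of constant mean curvature one in hyperbolic $3$-space has $m=2$, because the dual metric is complete \cite{Yu}. Theorem \ref{main} thus gives the following.

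\begin{theorem}
Let $g$ be one of these four maps, and suppose that it is nonconstant. Then the defects of distinct small functions different from $g$ add up to at most $4$ for maxfaces and for surfaces of constant mean curvature one. They add up to at most $3$ for improper affine fronts and for flat fronts.
\end{theorem}

\end{document}
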